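\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ot}{\otimes}
\newcommand{\re}{\mathrm{Re}\,}

\title[$H_1$-BMO duality and Fourier-Schur multipliers]{$H_1$-BMO duality on arbitrary von Neumann algebras and Fourier-Schur multipliers on $SU_q(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
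Let $\Phi$ be a semigroup of normal unital completely positive maps on an arbitrary von Neumann algebra. We prove that the column BMO space of its Poisson semigroup is dual to the Hardy space defined by the column Littlewood-Paley $g$-function, with absolute constants. The same holds for the BMO space of $\Phi$ itself if $\Phi$ is analytic on the predual. No trace, invariant state, symmetry, curvature condition or dilation is needed. The main tool is a stopping time theorem for quantum channels, based on the Bures metric. We then identify the $L_p$-bounded Fourier-Schur multipliers on $SU_q(2)$, for $1<p<\infty$, with explicit multipliers on matrix-valued functions on the circle.
\end{abstract}

\maketitle

\section{Introduction}

The Fefferman-Stein theorem \cite{FS72} identifies BMO with the dual of the Hardy space $H_1$. Much of its strength comes from the fact that the two spaces are defined independently: one by oscillation, the other by the $L_1$-norm of a square function. Both definitions still make sense when cubes are replaced by a semigroup. For semigroups with heat kernel bounds the duality was proved by Duong and Yan \cite{DY05}.

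\vspace{0.3cm}

On von Neumann algebras the duality is known for martingales \cite{PX97} and for operator-valued functions on $\R^n$ \cite{Mei07}. For a general Markov semigroup $\Phi$ on a von Neumann algebra $\cM$, Mei \cite{Mei08} and Junge and Mei \cite{JM12} studied the seminorm
\begin{equation}\label{Eqn=BMO}
\|x\|_{\BMO^c_\Phi}=\sup_{t>0}\|\Phi_t(|x-\Phi_t x|^2)\|_\infty^{1/2},\qquad x\in\cM .
\end{equation}
The resulting space has a predual, by \cite{JM12} in the tracial case and by Caspers and Vos \cite{CV} in the $\sigma$-finite case. However, the norm of that predual is defined by duality with BMO. Whether it is a natural Hardy space is asked in \cite[p.~741]{JM12} and in the introduction of \cite{CV}.

For semifinite algebras, \cite{Mei08} and \cite{Mei12} give a positive answer under further assumptions on the semigroup. Among them is an $L_{1/2}$-estimate that takes the place of the doubling property. The closest earlier result is a recent theorem of Mei \cite{MeiNew} for \emph{commutative} algebras. It states that for every symmetric sub-Markov semigroup on a measure space, the Poisson BMO space is the dual of the Hardy space of the vertical $g$-function.

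\vspace{0.3cm}

Our main result is the non-commutative duality theorem. By a Markov semigroup we mean any point-weak-$\ast$ continuous semigroup $\Phi$ of normal unital completely positive maps. It acts on $L_1(\cM)=\cM_*$ by preadjoints. Let $P$ be the subordinated Poisson semigroup and let $L_1^\circ(\cM)$ consist of all $f$ with $\|P_sf\|_1\to0$ as $s\to\infty$. Put
\[
\|f\|_{H_1^c}=\Big\|\Big(\int_0^\infty|\partial_sP_sf|^2\,s\,ds\Big)^{1/2}\Big\|_1,\qquad
H_1^c=\{f\in L_1^\circ(\cM):\|f\|_{H_1^c}<\infty\},
\]
and $\|f\|_{H_1^r}=\|f^*\|_{H_1^c}$. We call $\Phi$ \emph{analytic} if $t\mapsto\Phi_t$ is norm differentiable on $(0,\infty)$ and $K_\Phi=\sup_t\|t\partial_t\Phi_t:L_1(\cM)\to L_1(\cM)\|<\infty$.

\begin{thm}\label{Thm=Main}
Let $\Phi$ be a Markov semigroup on a von Neumann algebra $\cM$. For all $f\in L_1^\circ(\cM)$ we have, with absolute constants,
\[
\|f\|_{H_1^c}\approx\sup\{|\Tr(x^*f)|:x\in\cM,\ \|x\|_{\BMO^c_P}\le1\}.
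\]
If $\Phi$ is analytic, the same holds with $\BMO^c_\Phi$ in place of $\BMO^c_P$, with constants depending only on $K_\Phi$.
\end{thm}

In particular $\|f\|_1\lesssim\|f\|_{H_1^c}$, which is the reverse Littlewood-Paley-Stein inequality at $p=1$. The theorem also gives an atomic decomposition and a description of the full dual of $H_1^c$; see Corollary \ref{Cor=Atomic}. In the setting of \cite{CV} it takes the following form. The last isomorphism provides a predual for the space $\BMO$ itself, which was not obtained there.

\begin{thm}\label{Thm=CV}
Let $\Phi$ be a GNS-symmetric $\varphi$-modular Markov semigroup on a $\sigma$-finite von Neumann algebra $(\cM,\varphi)$. Let $\Theta=P$, or let $\Theta=\Phi$ if $\Phi$ is analytic. Then the abstract preduals $h_1^c(\cM,\Theta)$ and $h_1^r(\cM,\Theta)$ of \cite{CV} are naturally isomorphic to $H_1^c$ and $H_1^r$, and
\[
\BMO^r(\cM,\Theta)\approx(H_1^c)^*,\quad \BMO^c(\cM,\Theta)\approx(H_1^r)^*,\quad \BMO(\cM,\Theta)\approx(H_1^c+H_1^r)^*.
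\]
\end{thm}

Let us explain the difficulty. For functions one has $|Sf|\le S|f|$ for every Markov operator $S$. This makes the truncated square functions subsolutions of the evolution equation, from which the required Carleson embedding can be derived. For operators the inequality $|Sf|\le S|f|$ is false, already for $2\times2$ matrices. We show that the truncated square functions are nevertheless almost invariant in the Bures metric, with square summable errors. These errors are too large to be summed in $L_1$. We absorb them by a stopping time construction, Theorem \ref{Thm=Stopping}, in which level sets are replaced by metric projections in $L_2(\cM)$.

\vspace{0.3cm}

Our second result concerns the Fourier-Schur multipliers
\[
T_c\,u^{(l)}_{a,b}=c(l,a,b)\,u^{(l)}_{a,b}
\]
on $SU_q(2)$, $0<|q|<1$, where $u^{(l)}_{a,b}$ are the Peter-Weyl matrix coefficients. They were introduced in \cite{CV}, where $L_p$-bounds are proved for a class of symbols that depend only on $a+b$. We treat all symbols. Let $S_p$ be the Schatten class on $\ell_2(\N)$, with matrix units $e_{i,j}$.

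\begin{thm}\label{Thm=SU2}
Let $1<p<\infty$. Then $T_c$ is bounded (respectively completely bounded) on $L_p(SU_q(2))$ if and only if the map
\[
e_{i,j}\ot z^m\mapsto c\Big(\frac{i+j+|m|}2,\frac{i-j+m}2,\frac{i-j-m}2\Big)\,e_{i,j}\ot z^m
\]
is bounded (respectively completely bounded) on $L_p(\T;S_p)$.
\end{thm}

So the class of $L_p$-multipliers does not depend on $q$. A Mikhlin theorem in all three variables follows; see Corollary \ref{Cor=Mikhlin}.

\vspace{0.3cm}

\noindent\textit{Structure of the paper.} Section \ref{Sect=Prelim} collects facts on column spaces and Poisson semigroups. Section \ref{Sect=Stopping} contains the stopping time theorem. In Section \ref{Sect=Duality} we prove Theorems \ref{Thm=Main} and \ref{Thm=CV} and give examples. Section \ref{Sect=SU2}, which is independent of Sections \ref{Sect=Stopping} and \ref{Sect=Duality}, contains the proof of Theorem \ref{Thm=SU2}.

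\section{Preliminaries}\label{Sect=Prelim}

\subsection{General notation}
We write $X\lesssim Y$ if $X\le CY$ for an absolute constant $C$, and $X\approx Y$ if also $Y\lesssim X$. For Banach spaces, $\approx$ means isomorphic. We use Haagerup's spaces $L_p=L_p(\cM)$ and the trace $\Tr$ on $L_1$; see \cite{Terp81,PX03}.

A \emph{channel} is the preadjoint $S:L_1\to L_1$ of a normal unital completely positive map on $\cM$. It is completely positive and preserves $\Tr$. We use one symbol for the map on $\cM$, for its preadjoint and for their amplifications. Thus $\Tr(x\,Sf)=\Tr(S(x)f)$.

\subsection{Column spaces}
For a Hilbert space $\cK$ let $L_p(\cM;\cK_c)$ be the column subspace of $L_p(\cM\bar\ot\mathcal B(\cK\oplus\C))$. A column $U$ has modulus $|U|=(U^*U)^{1/2}\in L_p$, and $\|U\|_p=\||U|\|_p$. For $p<\infty$ the algebraic tensor product $L_p\ot\cK$ is dense. We write $(U,V)$ for the column obtained by stacking $U$ on $V$.

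We use H\"older's inequality, operator monotonicity of the square root and the following standard facts.
\begin{enumerate}[(C1)]
\item For columns $U,V$ we have $U^*U\le V^*V$ if and only if $U=cV$ for a contractive matrix $c$ over $\cM$.
\item Every positive element of $L_1(M_2(\cM))$ is the Gram matrix $[\xi_i^*\xi_j]$ of two columns $\xi_1,\xi_2$ over $L_2$, namely the columns of its square root.
\end{enumerate}
A $C^1$-function $F:[r_0,r_1]\to L_1$ defines the column $F(r_0)\ot1+\int F'(r)\ot1_{[r,r_1]}\,dr$ over $\cK=L_2[r_0,r_1]$. We denote it again by $F$ and write $\int|F(s)|^2ds$ for $F^*F$. Clearly
\begin{equation}\label{Eqn=C1}
\|F\|_{L_1(\cM;\cK_c)}\le(r_1-r_0)^{1/2}\Big(\|F(r_0)\|_1+\int_{r_0}^{r_1}\|F'(r)\|_1dr\Big).
\end{equation}

The next lemma is the telescoping step from the appendix of \cite{PX97}, written without inverses.

\begin{lem}\label{Lem=Telescope}
Let $U$ be a column over $L_1$ and let $B_0,B\in L_1^+$ satisfy $B^2=B_0^2+U^*U$. Then $U=hB^{1/2}$ for a column $h$ over $L_2$ with $\|h\|_2^2\le2\Tr(B-B_0)$.
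\end{lem}

\begin{proof}
By (C1), $(U,B_0)=(v,v_0)B$ for a contraction $(v,v_0)$. Put $h=vB^{1/2}$ and $h_0=v_0B^{1/2}$. Then $\|h\|_2^2+\|h_0\|_2^2\le\Tr B$, and $2\Tr B_0=2\Tr(h_0B^{1/2})\le\|h_0\|_2^2+\Tr B$. Add these inequalities.
\end{proof}

\subsection{Poisson semigroups}
The Poisson semigroup of $\Phi$ is the Markov semigroup
\[
P_s=\int_0^\infty\nu_s(v)\Phi_v\,dv,\qquad \nu_s(v)=\frac{s}{2\sqrt\pi}\,v^{-3/2}e^{-s^2/4v}.
\]
We put $\nu_s(v)=0$ for $v\le0$ and write $P_s'=\partial_sP_s$. Direct computation gives $\partial_v\nu_s=\partial_s^2\nu_s$ and
\begin{equation}\label{Eqn=Domination}
\nu_{t+s}\le(1+s/t)\,\nu_t,\qquad \nu_t(v-u)\le e^{9u/4t^2}\nu_t(v)\qquad(s,u\ge0).
\end{equation}
The second inequality holds because $-\partial_v\log\nu_t=\frac3{2v}-\frac{t^2}{4v^2}\le\frac9{4t^2}$. On $\cM$ and on $L_1$ we have
\begin{equation}\label{Eqn=Derivatives}
\|P_s^{(n)}\|\lesssim s^{-n}\quad(n\le3),\qquad P_s'P_t'=P_{s+t}'',\qquad \partial_u\Phi_uP_s=-\Phi_uP_s''.
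\end{equation}

The norm $\|f\|_{H_1^c}$ is understood as the supremum of the norms of the columns $s\mapsto s^{1/2}P_s'f$ over compact intervals in $(0,\infty)$. If it is finite, Lemma \ref{Lem=Telescope} and H\"older's inequality show that these columns form a Cauchy net. Their limit $U\in L_1(\cM;L_2(\R_+)_c)$ satisfies $\|U\|_1=\|f\|_{H_1^c}$.

Consider the contractions $(m_yF)(s)=(\frac s{s+y})^{1/2}F(s+y)$ on $L_2(\R_+)$. They form a semigroup and act on the column index. Evaluating both sides on compact intervals gives
\begin{equation}\label{Eqn=TwoActions}
P_yU=m_yU,\qquad y>0.
\end{equation}
Since $m_y\to1$ strongly as $y\to0$ and $m_y\to0$ strongly as $y\to\infty$, we obtain
\begin{equation}\label{Eqn=Approx}
\|Q_nf-f\|_{H_1^c}\to0,\qquad\text{where }Q_n=P_{1/n}-P_n,\quad f\in H_1^c.
\end{equation}

\section{A stopping time theorem for channels}\label{Sect=Stopping}

\subsection{The Bures metric}
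In this section a \emph{vector} is a finite column $\xi$ over $L_2$, to which we freely append zeros. Its \emph{density} is $\xi^*\xi\in L_1^+$. The Bures distance \cite{Bur69} between $G_1,G_2\in L_1^+$ is
\[
d(G_1,G_2)=\inf\{\|\xi_1-\xi_2\|_2:\xi_1^*\xi_1=G_1,\ \xi_2^*\xi_2=G_2\}.
\]
The first two parts of the next lemma are well known.

\begin{lem}\label{Lem=Bures}
\begin{enumerate}[(i)]
\item If $\xi$ has density $G_1$ and $\delta>d(G_1,G_2)$, then some vector $\xi'$ with density $G_2$ satisfies $\|\xi-\xi'\|_2<\delta$. Hence $d$ satisfies the triangle inequality.
\item If $G_1\le G_2$, then $d(G_1,G_2)^2\le\Tr(G_2-G_1)$.
\item Let $S$ be a channel and let $U\in L_1(\cM;\cK_c)$ satisfy $|SU|\le|U|$. Then
\[
d(S|U|,|U|)^2\le6\,(\|U\|_1-\|SU\|_1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose $\xi_1,\xi_2$ with densities $G_1,G_2$ at distance less than $\delta$. By (C1), $\xi=c\xi_1$ for a contraction $c$, and $(1-c^*c)^{1/2}\xi_1=0$ since the norms agree. The isometry $v=(c,(1-c^*c)^{1/2})$ sends $\xi_1$ to $(\xi,0)$. Take $\xi'=v\xi_2$.

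(ii) Use the vectors $(G_1^{1/2},0)$ and $(G_1^{1/2},(G_2-G_1)^{1/2})$.

(iii) Let $U=vG$ and $SU=v'G'$ be the polar decompositions. Apply $S$ to the first matrix below and compress by $\mathrm{diag}(v',1)$. This gives the second matrix:
\[
\begin{pmatrix}vGv^*&U\\U^*&G\end{pmatrix}\ge0,\qquad
\begin{pmatrix}Z&G'\\G'&SG\end{pmatrix}\ge0,\qquad\text{with }\Tr Z\le\Tr G .
\]
By (C2) there are vectors with $\xi^*\xi=Z$, $\eta^*\eta=SG$ and $\xi^*\eta=G'$. Put $e=(\xi-\eta)/2$ and $\zeta=\eta+e$. Then $4\|e\|_2^2\le2\Tr(G-G')$ and $\zeta^*\zeta=G'+e^*e$. By (i) and (ii),
\[
d(SG,G)\le d(SG,\zeta^*\zeta)+d(\zeta^*\zeta,G')+d(G',G)\le2\|e\|_2+\Tr(G-G')^{1/2}.
\]
It remains to note that $(1+\sqrt2)^2\le6$.
\end{proof}

\subsection{The excess of one density over another}
Let $G,W\in L_1^+$. By (C1), the set $C_W$ of vectors $\eta$ of a given length with $\eta^*\eta\le W$ is convex and weakly compact.

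\begin{defi}
Let $\xi$ have density $G$, let $\eta$ be the point of $C_W$ nearest to $\xi$, and put $\zeta=\xi-\eta$. The \emph{excess} of $G$ over $W$ is $\Delta(G,W)=\zeta^*\zeta\in L_1^+$.
\end{defi}

This does not depend on $\xi$. Indeed, let $\eta_0\in L_2$ be the nearest point for $\xi_0=G^{1/2}$. By uniqueness, the support projection of $G$ fixes $\eta_0$. Let $\xi=v\xi_0$ be the polar decomposition. For every $\eta\in C_W$ we have
\[
\|\xi-\eta\|_2\ge\|\xi_0-v^*\eta\|_2\ge\|\xi_0-\eta_0\|_2=\|\xi-v\eta_0\|_2 .
\]
So $v\eta_0$ is the nearest point for $\xi$, and the residual is $v(\xi_0-\eta_0)$.

For functions, $\Delta(G,W)=(\sqrt G-\sqrt W)_+^2$. In general, $\xi=\eta+\zeta$ gives
\begin{equation}\label{Eqn=Cover}
G\le2W+2\Delta(G,W),\qquad \Delta(G,W)\le2G+2W.
\end{equation}

Fix $H\in L_1^+$ and put
\[
\Psi(W)=\|(W,8H)\|_1=\Tr\big((W^2+64H^2)^{1/2}\big).
\]
Then $\Psi$ is $1$-Lipschitz on $L_1$ and $\Psi(W)\ge\Tr W$. Potentials of this form underlie \cite{PX97} and also the analysis of adaptive gradient methods in \cite{DHS11}. Our first lemma says that adding excess to $W$ increases $\Psi$ at most half as fast as it increases the trace.

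\begin{lem}\label{Lem=Potential}
Suppose that $G^2\le H^2$ and let $\Delta=\Delta(G,W)$. For $0<\tau\le\frac18$,
\[
\Psi(W+\tau\Delta)\le\Psi(W)+\tfrac12\tau\Tr\Delta .
\]
\end{lem}

\begin{proof}
Take $\xi=G^{1/2}$. Then $\eta=aW^{1/2}$ for a contraction $a\in\cM$. Put $\rho=\zeta W^{1/2}\in L_1$.

\vspace{0.2cm}
\noindent\textit{The optimality condition.} Since $\eta$ is the nearest point, $\re\Tr(\rho^*(a'-a))\le0$ for all contractions $a'\in\cM$. So $\re\Tr(\rho^*a)=\|\rho\|_1$. Write $\rho=\beta^2u$ with $\beta=|\rho^*|^{1/2}$ and $u$ the polar part. Then
\[
\re\langle\beta u,\beta a\rangle=\|\rho\|_1=\|\beta u\|_2^2\ge\|\beta a\|_2^2 ,
\]
which forces $\beta a=\beta u$. Thus $\beta(1-aa^*)\beta=0$, and so $\beta aa^*=\beta$. Consequently
\[
R:=\zeta\eta^*=\rho a^*=\beta^2\ge0,\qquad R\eta=\rho W^{1/2}=\zeta W .
\]
Now $\xi\xi^*=\eta\eta^*+2R+\zeta\zeta^*\ge\zeta\zeta^*$. By (C1), $\zeta=\xi L$ for a contraction $L\in\cM$. Hence $R\xi=\zeta(\xi-\zeta)^*\xi=\zeta(1-L^*)G$, and
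\[
\Delta W=\zeta^*R(\xi-\zeta)=XG-\zeta^*R\zeta,\qquad\text{where }X=\Delta(1-L^*).
\]
We conclude that $\Delta W+W\Delta\le XG+GX^*$, with $\|X\|_1\le2\Tr\Delta$.

\vspace{0.2cm}
\noindent\textit{Estimate of the potential.} Put $N=(W^2+64H^2)^{1/2}$. By (C1), $G=cN$ with $\|c\|\le\frac18$. Let $Y=Xc$, so that $\|Y\|_1\le\frac14\Tr\Delta$. Then
\[
(W+\tau\Delta)^2+64H^2\le N^2+\tau(YN+NY^*)+\tau^2\Delta^2\le|N+\tau Y^*|^2+\tau^2\Delta^2 .
\]
Therefore
\[
\Psi(W+\tau\Delta)\le\|(N+\tau Y^*,\tau\Delta)\|_1\le\|(N,\tau\Delta)\|_1+\tfrac14\tau\Tr\Delta .
\]
By \eqref{Eqn=Cover} we have $\Delta\le4N$, so $\Delta^{1/2}=2c'N^{1/2}$ for a contraction $c'$. Thus $(N,\tau\Delta)=(N^{1/2},2\tau\Delta^{1/2}c')N^{1/2}$, and H\"older's inequality gives
\[
\|(N,\tau\Delta)\|_1\le(\Tr N+4\tau^2\Tr\Delta)^{1/2}(\Tr N)^{1/2}\le\Tr N+2\tau^2\Tr\Delta .
\]
As $2\tau^2\le\tau/4$, the lemma follows.
\end{proof}

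The second lemma converts almost invariance in the Bures metric into almost invariance of the excess in $L_1$. It is essential that the error is quadratic in the distance.

\begin{lem}\label{Lem=Stability}
There is an absolute constant $C_0\ge1$ such that for every channel $S$ and all $G,W\in L_1^+$, the excess $\Delta=\Delta(G,W)$ satisfies
\[
\|S\Delta-\Delta\|_1\le\tfrac18\Tr\Delta+C_0\big(d(SG,G)^2+\|SW-W\|_1\big).
\]
\end{lem}

\begin{proof}
Put $\varrho=|SW-W|$ and $j=(\Tr\Delta)^{1/2}$. Fix $E>d(SG,G)+\|\varrho\|_1^{1/2}$. Apply $S$ to the Gram matrix of $\zeta,\eta$. By (C2) we get vectors $\tilde\zeta,\tilde\eta$ with
\[
\tilde\zeta^*\tilde\zeta=S\Delta,\qquad\tilde\eta^*\tilde\eta\le SW\le W+\varrho,\qquad(\tilde\zeta+\tilde\eta)^*(\tilde\zeta+\tilde\eta)=SG .
\]
By (C1), $\tilde\eta=c_1W^{1/2}+c_2\varrho^{1/2}$ with contractions $c_1,c_2$. So $\eta'=c_1W^{1/2}$ lies in $C_W$, and $\|\tilde\eta-\eta'\|_2\le\|\varrho\|_1^{1/2}$. By Lemma \ref{Lem=Bures}(i) there is then a vector $\xi'$ with density $G$ such that $\zeta'=\xi'-\eta'$ satisfies $\|\zeta'-\tilde\zeta\|_2\le E$.

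Let $\eta''$ be the point of $C_W$ nearest to $\xi'$ and put $\zeta''=\xi'-\eta''$. Then $\zeta''$ has density $\Delta$, so $\|\zeta''\|_2=\|\tilde\zeta\|_2=j$. By convexity of $C_W$,
\[
\|\zeta'-\zeta''\|_2^2=\|\eta'-\eta''\|_2^2\le\|\zeta'\|_2^2-j^2\le2jE+E^2 .
\]
Hence $\|\tilde\zeta-\zeta''\|_2\le2E+(2jE)^{1/2}$, and
\[
\|S\Delta-\Delta\|_1\le2j\|\tilde\zeta-\zeta''\|_2\le4jE+2\sqrt2\,j^{3/2}E^{1/2}.
\]
By Young's inequality this is at most $\frac18j^2+CE^2$. Let $E$ decrease to its lower bound.
\end{proof}

\subsection{The stopping time theorem}
In the next theorem one should think of $S_k$ as averaging at the $k$-th scale, with the scales becoming finer as $k$ increases.

\begin{thm}\label{Thm=Stopping}
Let $S_1,\dots,S_n$ be channels with $\sum_{k>j}\|S_kS_j-S_j\|\le\sigma$ for all $j$. Let $G_1,\dots,G_n,H\in L_1^+$ satisfy $G_k^2\le H^2$. Then there are $\Delta_1,\dots,\Delta_n\in L_1^+$ such that
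\[
G_k\le2\Delta_k+2\sum_{j<k}S_j\Delta_j,\qquad
\sum_k\Tr\Delta_k\lesssim(1+\sigma)\Tr H+\sum_kd(S_kG_k,G_k)^2 .
\]
\end{thm}

\begin{proof}
Put $\tau=(16C_0(1+\sigma))^{-1}$ and define recursively
\[
W_1=0,\qquad\Delta_k=\Delta(G_k,W_k),\qquad W_{k+1}=W_k+\tau S_k\Delta_k .
\]
The first assertion follows from \eqref{Eqn=Cover}. Write $\Sigma=\sum_k\Tr\Delta_k$ and $d_k=d(S_kG_k,G_k)$. By the assumption on the channels,
\[
\sum_k\|S_kW_k-W_k\|_1\le\tau\sum_j\sum_{k>j}\|S_kS_j-S_j\|\Tr\Delta_j\le\tau\sigma\Sigma .
\]
Lemmas \ref{Lem=Potential} and \ref{Lem=Stability} give
\begin{align*}
\Psi(W_{k+1})&\le\Psi(W_k+\tau\Delta_k)+\tau\|S_k\Delta_k-\Delta_k\|_1\\
&\le\Psi(W_k)+\tfrac58\tau\Tr\Delta_k+C_0\tau\big(d_k^2+\|S_kW_k-W_k\|_1\big).
\end{align*}
Sum over $k$ and use $C_0\tau\sigma\le\frac18$. This yields
\[
\tau\Sigma=\Tr W_{n+1}\le\Psi(W_{n+1})\le8\Tr H+\tfrac34\tau\Sigma+C_0\tau\sum_kd_k^2 ,
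\]
which is the second assertion.
\end{proof}

\section{BMO spaces and $H_1$-BMO duality}\label{Sect=Duality}

Throughout this section $\Phi$ is a Markov semigroup on $\cM$, with Poisson semigroup $P$.

\subsection{Carleson measures and atoms}
We begin with a weighted form of Stein's energy estimate \cite{Ste70}.

\begin{lem}\label{Lem=Weighted}
Let $t>0$, $g\in L_1^+$ and $w=P_tg$.
\begin{enumerate}[(i)]
\item For $x\in\cM$ we have $\int_0^{4t}\|P_s'(x)w^{1/2}\|_2^2\,s\,ds\lesssim\|xw^{1/2}\|_2^2$.
\item For $h\in L_2$ there is a smooth function $F:(0,\infty)\to L_2$ such that $P_s(hw^{1/2})=F(s)w^{1/2}$, $\|F(s)\|_2^2\le(1+s/t)\|h\|_2^2$ and $\int_0^{4t}\|F'(s)\|_2^2\,s\,ds\lesssim\|h\|_2^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cK$ be the closure of $\cM w^{1/2}$ in $L_2$. For a map $T$ on $\cM$ write $\hat T(xw^{1/2})=T(x)w^{1/2}$, whenever this defines a bounded operator on $\cK$. If $T=\int\kappa(v)\Phi_v\,dv$ with $|\kappa|\le C\nu_r$, then convexity and the Kadison-Schwarz inequality give $|Tx|^2\le C^2P_r|x|^2$. By \eqref{Eqn=Domination} we get $\|\hat T\|^2\le C^2(1+r/t)$. In the same way $\|\hat\Phi_u\|^2\le e^{9u/4t^2}$.

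Every partial derivative of $\nu_s(v)$ is $O(\nu_r(v))$, locally uniformly in $s>r$. Hence $s\mapsto\hat P_s$ is smooth in operator norm. Using also \eqref{Eqn=Domination}, we have in operator norm
\[
\hat\Phi_u\hat P_s=\hat P_s\hat\Phi_u=\hat P_s-u\hat P_s''+O(u^2),\qquad u\downarrow0 .
\]
In (ii) we may assume that $h\in\cK$, and then $P_s(hw^{1/2})=(\hat P_s^*h)w^{1/2}$ by duality. So it suffices to estimate $F(s)=\hat P_sh$ and $F(s)=\hat P_s^*h$ for $h\in\cK$.

In both cases put $\phi=\|F\|_2^2$, so that $\phi(s)\le(1+s/t)\|h\|_2^2$. The expansion above gives $\|F-uF''+O(u^2)\|_2^2\le e^{9u/4t^2}\phi$. Comparing the terms of first order in $u$,
\[
\phi''=2\|F'\|_2^2+2\re\langle F'',F\rangle\ge2\|F'\|_2^2-\frac9{4t^2}\phi .
\]
Multiply by $\chi(s)=(s-r)(8t-s)^2/t^2$ and integrate by parts over $[r,8t]$:
\[
2\int_r^{8t}\chi\|F'\|_2^2\,ds\le\chi'(r)\phi(r)+\int_r^{8t}\Big(\chi''+\frac{9\chi}{4t^2}\Big)\phi\,ds\lesssim\|h\|_2^2 .
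\]
Now let $r\to0$.
\end{proof}

For symmetric semigroups on semifinite algebras, estimates of the following type are in \cite{Mei08,JM12}.

\begin{lem}\label{Lem=Carleson}
Let $x\in\cM$ and $\|x\|_{\BMO^c_P}\le1$. For all $s>0$ and $0<r<4t$,
\[
\|P_s'x\|_\infty\lesssim\frac1s,\qquad\Big\|P_t\int_r^{4t}|P_s'x|^2\,s\,ds\Big\|_\infty\lesssim1 .
\]
\end{lem}

\begin{proof}
By Kadison-Schwarz, $\|P_sx-P_{2s}x\|_\infty\le1$. So $P_{2s}'x-P_{3s}'x=P_s'(P_sx-P_{2s}x)$ has norm $\lesssim1/s$. Summing along a geometric sequence of ratio $3/2$ gives the first estimate.

For the second, write $x=z+P_tx$. The contribution of $P_tx$ is $\lesssim\int_0^{4t}s(s+t)^{-2}ds\lesssim1$. The contribution of $z$, tested against $g\in L_1^+$, is $\lesssim\Tr(P_t(|z|^2)g)\le\Tr g$ by Lemma \ref{Lem=Weighted}(i).
\end{proof}

Following \cite{Mei12}, we call an element
\[
a=(1-P_t)\big(h(P_tg)^{1/2}\big),\qquad t>0,\quad\|h\|_2\le1,\quad g\in L_1^+,\quad\Tr g\le1,
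\]
an \emph{atom}. Since $\Tr(x^*a)=\langle(x-P_tx)(P_tg)^{1/2},h\rangle$, we have
\begin{equation}\label{Eqn=AtomsNorm}
\|x\|_{\BMO^c_P}=\sup\{|\Tr(x^*a)|:a\text{ an atom}\},\qquad x\in\cM .
\end{equation}

\begin{lem}\label{Lem=Atoms}
Every atom $a$ lies in $H_1^c$, and $\|a\|_{H_1^c}\lesssim1$.
\end{lem}

\begin{proof}
Put $w=P_tg$. By Lemma \ref{Lem=Weighted}(ii), $a=h'w^{1/2}$ with $\|h'\|_2\le1+\sqrt2$. Apply the same lemma to $h'$. On $(0,t]$ the column $s^{1/2}P_s'a$ equals $(s^{1/2}F'(s))\,w^{1/2}$, so its norm is $\lesssim1$ by H\"older's inequality.

For $s\ge t$, \eqref{Eqn=Derivatives} gives $\|P_s^{(n)}a\|_1\lesssim ts^{-n-1}$ for $n=0,1,2$. So $a\in L_1^\circ$. By \eqref{Eqn=C1}, the part of the column over $[2^kt,2^{k+1}t]$ has norm $\lesssim2^{-k}$. Sum over $k\ge0$.
\end{proof}

\subsection{The duality inequality}
The next proof starts from Fefferman's Cauchy-Schwarz argument with truncated square functions, as adapted to operators in \cite{PX97,Mei08}. The new step is the estimate of the second factor.

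\begin{prop}\label{Prop=Fefferman}
For $x\in\cM$ and $f\in H_1^c$ we have $|\Tr(x^*f)|\lesssim\|x\|_{\BMO^c_P}\|f\|_{H_1^c}$.
\end{prop}

\begin{proof}
Assume that $\|x\|_{\BMO^c_P}\le1$. We have $P_rf\to f$ as $r\to0$ and $P_rf\to0$ as $r\to\infty$. Moreover $rP_r'f\to0$ at both ends. At $0$ this follows from \eqref{Eqn=Derivatives} and density of $\bigcup_\varepsilon P_\varepsilon L_1$, and at $\infty$ from $P_r'f=P_{r/2}'P_{r/2}f$. Integration by parts gives $f=4\int_0^\infty sP_{2s}''f\,ds$ as an improper integral in $L_1$. With $y_k=2^{-k}$ and $I_k=[2y_k,4y_k]$ we obtain
\begin{equation}\label{Eqn=Reproducing}
\Tr(x^*f)=4\lim_{n\to\infty}\sum_{|k|\le n}\int_{I_k}\Tr\big((P_s'x)^*P_s'f\big)\,s\,ds .
\end{equation}
Fix $n$. All indices below range over $-n,\dots,n$.

\vspace{0.2cm}
\noindent\textit{Majorization of the truncated square functions.} Let $U$ be the column of $f$. Put $H=|U|$ and $G(y)=|P_yU|$, so that
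\[
G(y)^2=\int_y^\infty|P_s'f|^2(s-y)\,ds .
\]
By \eqref{Eqn=TwoActions}, $G(2y)^2\le G(y)^2\le H^2$. Put $G_k=G(y_k)$ and $S_k=P_{y_k}$. Lemma \ref{Lem=Bures}(iii), applied to the column $P_{y_k}U$, gives
\[
\sum_kd(S_kG_k,G_k)^2\le6\sum_k\Tr\big(G(y_k)-G(2y_k)\big)\le6\Tr H .
\]
By \eqref{Eqn=Derivatives}, $\|S_kS_j-S_j\|\lesssim2^{j-k}$. So Theorem \ref{Thm=Stopping} applies with an absolute constant $\sigma$. It provides $\Delta_k\in L_1^+$ with
\[
G_k\le2\Delta_k+2\sum_{j<k}P_{y_j}\Delta_j,\qquad\sum_k\Tr\Delta_k\lesssim\Tr H .
\]
Put $\mu_k=\int_{I_k}|P_s'x|^2\,s\,ds\in\cM^+$. By Lemma \ref{Lem=Carleson},
\begin{equation}\label{Eqn=Embedding}
\sum_k\Tr(\mu_kG_k)\le2\sum_j\Big\|\mu_j+P_{y_j}\sum_{k>j}\mu_k\Big\|_\infty\Tr\Delta_j\lesssim\Tr H .
\end{equation}

\vspace{0.2cm}
\noindent\textit{The Cauchy-Schwarz argument.} Let $U_k$ be the part of $U$ over $I_k$ and put $B_k=(\sum_{j\le k}|U_j|^2)^{1/2}$. Since $s\le2(s-y_k)$ for $s\ge2y_k$, we have $B_k^2\le2G_k^2$, and hence $B_k\le\sqrt2\,G_k$. By Lemma \ref{Lem=Telescope}, $U_k=h_kB_k^{1/2}$ with $\sum_k\|h_k\|_2^2\le2\Tr H$.

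Let $X_k$ be the column $s^{1/2}P_s'x$ over $I_k$, so that $X_k^*X_k=\mu_k$. The $k$-th term in \eqref{Eqn=Reproducing} is $\Tr(X_k^*U_k)=\langle X_kB_k^{1/2},h_k\rangle$. By \eqref{Eqn=Embedding},
\[
\Big|\sum_k\Tr(X_k^*U_k)\Big|\le\Big(\sum_k\|h_k\|_2^2\Big)^{1/2}\Big(\sum_k\Tr(\mu_kB_k)\Big)^{1/2}\lesssim\Tr H=\|f\|_{H_1^c}.\qedhere
\]
\end{proof}

Next we compare the two BMO-norms.

\begin{prop}\label{Prop=Compare}
For $x\in\cM$ we have $\|x\|_{\BMO^c_P}\lesssim\|x\|_{\BMO^c_\Phi}$. If $\Phi$ is analytic, then also $\|x\|_{\BMO^c_\Phi}\lesssim(1+K_\Phi)^{1/2}\|x\|_{\BMO^c_P}$.
\end{prop}

\begin{proof}
Let $\|x\|_{\BMO^c_\Phi}\le1$, so that $\|\Phi_rx-\Phi_{2r}x\|_\infty\le1$ for all $r$. Given $u,v>0$, let $n\ge0$ be minimal with $v'=2^{-n}v\le u$. Then $\|\Phi_{v'}x-\Phi_vx\|_\infty\le n$ and $\Phi_u|x-\Phi_{v'}x|^2\le1$. Hence $\|\Phi_u|x-\Phi_vx|^2\|_\infty\le(1+n)^2$. By convexity,
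\[
\|P_t|x-P_tx|^2\|_\infty\le\iint(2+|\log_2(v/u)|)^2\nu_t(u)\nu_t(v)\,du\,dv .
\]
This integral is finite and independent of $t$.

Now let $\Phi$ be analytic, let $r=t^2$ and let $g\in L_1^+$. We have
\[
\Phi_rg=\frac2r\int_{r/2}^r\big(\Phi_vg+(v-r/2)\Phi_v'g\big)dv,\qquad\Phi_v'g\le\Phi_{v-r/4}|\Phi_{r/4}'g| .
\]
Since $\nu_t\gtrsim1/r$ on $[r/4,r]$, it follows that $\Phi_rg\le CP_t(g+r|\Phi_{r/4}'g|)$. By duality,
\[
\|\Phi_ry\|_\infty\lesssim(1+K_\Phi)\|P_ty\|_\infty,\qquad y\in\cM^+ .
\]
It remains to show that $\|P_t|x-\Phi_rx|^2\|_\infty\lesssim1$ when $\|x\|_{\BMO^c_P}\le1$. Write $x=z+P_tx$. By Kadison-Schwarz,
\[
P_t|z-\Phi_rz|^2\le2(1+\Phi_r)P_t|z|^2\le4 .
\]
By \eqref{Eqn=Derivatives} and Lemma \ref{Lem=Carleson}, $\|(1-\Phi_r)P_tx\|_\infty\le r\|P_{t/2}'P_{t/2}'x\|_\infty\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Main}]
Proposition \ref{Prop=Fefferman} bounds the supremum by $C\|f\|_{H_1^c}$. For the converse, fix a compact interval $I\subseteq(0,\infty)$. By \eqref{Eqn=C1}, the map $\Gamma:g\mapsto(s^{1/2}P_s'g)_{s\in I}$ is bounded from $L_1$ into the column space. Choose a functional $\Lambda$ of norm one with $\Lambda(\Gamma f)=\|\Gamma f\|_1$, and define $x\in\cM$ by $\Tr(x^*g)=\Lambda(\Gamma g)$. By \eqref{Eqn=AtomsNorm} and Lemma \ref{Lem=Atoms}, $\|x\|_{\BMO^c_P}\lesssim1$. As $\Tr(x^*f)=\|\Gamma f\|_1$ and $I$ is arbitrary, the first statement follows. The second follows from Proposition \ref{Prop=Compare}.
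\end{proof}

\subsection{The dual of $H_1^c$}
By Theorem \ref{Thm=Main} and Lemma \ref{Lem=Carleson}, each $Q_n=P_{1/n}-P_n$ is bounded from $L_1$ into $H_1^c$, and likewise into $H_1^r$.

\begin{cor}\label{Cor=Atomic}
\begin{enumerate}[(i)]
\item We have $\|f\|_1\lesssim\|f\|_{H_1^c}$ on $H_1^c$, and $H_1^c$ is a Banach space.
\item For every $\ell\in(H_1^c)^*$ there are $x_n\in\cM$ with $\|x_n\|_{\BMO^c_P}\lesssim\|\ell\|$ and $\ell(f)=\lim_n\Tr(x_n^*f)$ for all $f\in H_1^c$.
\item Every $f\in H_1^c$ is a sum $\sum_i\lambda_ia_i$ of multiples of atoms, with $\sum_i|\lambda_i|\lesssim\|f\|_{H_1^c}$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) The inequality holds since $\|x\|_{\BMO^c_P}\le2\|x\|_\infty$. Completeness follows because the Hardy norm is lower semicontinuous on $L_1$.

(ii) and (iii). By Kadison-Schwarz,
\[
|\Tr(x^*P_s(hw^{1/2}))|\le\|h\|_2\|x(P_sw)^{1/2}\|_2,\qquad x\in\cM .
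\]
So $P_s(hw^{1/2})=h'(P_sw)^{1/2}$ with $\|h'\|_2\le\|h\|_2$, and therefore $P_s$ maps atoms to atoms. Define $x_n\in\cM$ by $\Tr(x_n^*f)=\ell(Q_nf)$. By \eqref{Eqn=AtomsNorm},
\[
\|x_n\|_{\BMO^c_P}\le2\sup_a|\ell(a)|\lesssim\|\ell\| ,
\]
where $a$ runs over the atoms. Together with \eqref{Eqn=Approx} this proves (ii). Proposition \ref{Prop=Fefferman} now gives $\|\ell\|\lesssim\sup_a|\ell(a)|$. So the summation map from $\ell_1(\text{atoms})$ to $H_1^c$ has an adjoint that is bounded below. This proves (iii).
\end{proof}

We turn to the setting of \cite[Section 4]{CV}, which we recall. Let $D\in L_1$ be the density of $\varphi$. The semigroup $\Theta$ extends to $L_2$ and $L_1$, compatibly with multiplication by $D^{1/2}$ on either side. By symmetry, the extension to $L_1$ is the preadjoint. Let $L_2^\circ$ be the orthogonal complement of the fixed vectors; it is the same for $\Phi$ and $P$.

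The unit ball of $\BMO^c(\cM,\Theta)$ consists of all $\xi\in L_2^\circ$ with
\begin{equation}\label{Eqn=CVBall}
\Theta_t|\xi-\Theta_t\xi|^2\le D,\qquad t>0,
\end{equation}
and $\BMO^r=(\BMO^c)^*$ as a set of adjoint operators. For $\xi=xD^{1/2}$ the norm agrees with \eqref{Eqn=BMO}. The space $h_1^c$ is the completion of $L_2^\circ$ in the norm
\[
\|y\|_{h_1^c}=\sup\{|\Tr(\xi^*y)|:\|\xi\|_{\BMO^c}\le1\}\le\|y\|_2 .
\]
By \cite[Theorem 4.5]{CV} its dual is $\BMO^r$, and symmetrically for $h_1^r$. Finally, $\BMO$ consists of the pairs $x_c\in\BMO^c$, $x_r\in\BMO^r$ with $D^{1/2}x_c=x_rD^{1/2}$.

\begin{proof}[Proof of Theorem \ref{Thm=CV}]
Let $y\in L_2^\circ$ and $f=yD^{1/2}\in L_1^\circ$. We claim that $\|y\|_{h_1^c}\approx\|f\|_{H_1^c}$.

Let $x\in\cM$ and $Ex=\lim_t\Theta_tx$; this limit exists by \cite[Lemma 4.2]{CV}. Then $\xi=(x-Ex)D^{1/2}$ lies in $\BMO^c$, has norm $\|x\|_{\BMO^c_\Theta}$ and satisfies $\Tr(\xi^*y)=\Tr(x^*f)$. By Theorem \ref{Thm=Main}, $\|f\|_{H_1^c}\lesssim\|y\|_{h_1^c}$.

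Conversely, let $\xi$ satisfy \eqref{Eqn=CVBall}. The inequality $|\Theta_s\eta|^2\le\Theta_s|\eta|^2$ extends by density to all $\eta\in L_2$. It shows that $\|\Theta_s\xi\|_{\BMO^c}\le1$ and that $|\Theta_t\xi-\Theta_{2t}\xi|^2\le D$. By (C1),
\[
\Theta_{2^{-n}}\xi-\Theta_{2^n}\xi=x_nD^{1/2}\qquad\text{with }x_n\in\cM,\quad\|x_n\|_{\BMO^c_\Theta}\le2 .
\]
These vectors converge to $\xi$ in $L_2$. So $|\Tr(\xi^*y)|=\lim_n|\Tr(x_n^*f)|\lesssim\|f\|_{H_1^c}$, which proves the claim.

By \eqref{Eqn=Approx} and the boundedness of $Q_n:L_1\to H_1^c$, the elements $Q_n(D^{1/2}zD^{1/2})$ with $z\in\cM$ are dense in $H_1^c$. In the same way they are dense in $H_1^r$ and in $H_1^c\cap H_1^r$. Hence $y\mapsto yD^{1/2}$ extends to an isomorphism $h_1^c\to H_1^c$. The row case is symmetric, and the first two dualities follow.

A functional on $H_1^c+H_1^r$ is thus a pair $x_r\in\BMO^r$, $x_c\in\BMO^c$ whose actions agree on the intersection. On $Q_n(D^{1/2}zD^{1/2})$ these actions are $\Tr(x_rD^{1/2}Q_nz)$ and $\Tr(D^{1/2}x_cQ_nz)$. They agree for all $n$ and $z$ exactly when every $Q_n$ annihilates $D^{1/2}x_c-x_rD^{1/2}$. This element lies in $L_1^\circ$, so the condition means that it is zero.
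\end{proof}

\begin{rem}
The statements about $P$ hold for every $\Phi$. For the heat semigroup on $L_\infty(\R^n)\bar\ot\cM$ they give an operator-valued duality theorem as in \cite{Mei07}, now with constants independent of $n$.

Here are two analytic semigroups. The semigroup on $SU_q(2)$ used in \cite{CV} is analytic, since it averages an action of $\T$ against the heat kernel. The semigroup $\lambda(g)\mapsto e^{-t|g|}\lambda(g)$ on a free group factor is analytic too. Indeed, the multiplier $z^{|g|}$ has norm at most $|1-z^2|/(1-|z|^2)$ for $|z|<1$ by \cite{HSS10}.
\end{rem}

\begin{rem}
The second statement of Theorem \ref{Thm=Main} needs some hypothesis on $\Phi$. Let $\Phi$ be the rotation semigroup on $L_\infty(\T)$. Then $\|x-\int x\|_\infty\le\|x\|_{\BMO^c_\Phi}$, so the supremum taken over $\BMO^c_\Phi$ is at most $\|f\|_1$. Let $f$ be the $N$-th Fej\'er kernel minus $1$. The Fourier coefficient at $n\approx s^{-2}$ shows that $\|sP_s'f\|_1\gtrsim1$ for $2N^{-1/2}\le s\le1$. By Minkowski's inequality $\|f\|_{H_1^c}\gtrsim(\log N)^{1/2}$, whereas $\|f\|_1\le2$. We do not claim that analyticity is a necessary condition.
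\end{rem}

\section{$L_p$-boundedness of Fourier-Schur multipliers on $SU_q(2)$}\label{Sect=SU2}

In this section $0<|q|<1$ and $1<p<\infty$, and constants may depend on $q$ and $p$. We put $Q=q^2$ and $(x)_n=\prod_{k=0}^{n-1}(1-xQ^k)$ for $0\le n\le\infty$.

\subsection{The quantum group $SU_q(2)$}
As in \cite[Section 5 and Appendix B]{CV}, we have $L_\infty(SU_q(2))=\mathcal B(\ell_2(\N))\bar\ot L_\infty(\T)$, with generators
\[
\alpha=\sum_{j\ge1}(1-Q^j)^{1/2}e_{j-1,j}\ot1,\qquad\gamma=\sum_{j\ge0}q^je_{j,j}\ot z .
\]
The Haar state has density $D=(1-Q)\sum_jQ^je_{j,j}$. So $L_p(SU_q(2))=L_p(\T;S_p)$, and $T_c$ acts by $xD^{1/p}\mapsto T_c(x)D^{1/p}$. Complete boundedness refers to tensoring with the identity of $S_p$.

We label the matrix coefficients as in \cite[Section 5.5]{CV} and put
\begin{equation}\label{Eqn=Index}
i=l+\min(a,b),\qquad j=l-\max(a,b),\qquad m=a-b .
\end{equation}
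This is a bijection onto $\N\times\N\times\Z$. Its inverse is $2l=i+j+|m|$, $2a=i-j+m$, $2b=i-j-m$. Such a relabelling is familiar from the limit $q\to0$ of the regular representation; compare \cite{Con04}. Theorem \ref{Thm=SU2} is an immediate consequence of the following statement.

\begin{thm}\label{Thm=Basis}
There is a complete isomorphism $V$ of $L_p(\T;S_p)$ that sends each $e_{i,j}\ot z^m$ to a non-zero multiple of $u^{(l)}_{a,b}D^{1/p}$, where the indices are related by \eqref{Eqn=Index}.
\end{thm}

\subsection{Matrix entries of the Peter-Weyl basis}
Fix $k=i-j$ and $m$. Put $A=Q^{|m|}$, $B=Q^{|k|}$, $n=\min(i,j)$ and $n'=\max(i,j)$. For $t\in\N$ let $E_t=e_{i',j'}\ot z^m$, where $i'-j'=k$ and $\min(i',j')=t$.

Let $\gamma_m=\gamma^m$ for $m\ge0$ and $\gamma_m=(\gamma^*)^{|m|}$ for $m<0$. By \cite[Section 4.2.4]{KS97}, $u^{(l)}_{a,b}$ equals $(\alpha^*)^k\gamma_m\,\pi(\gamma^*\gamma)$ if $k\ge0$ and $\pi(\gamma^*\gamma)\gamma_m\alpha^{|k|}$ if $k<0$. Here $\pi$ is a polynomial of degree $n$. In both cases
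\[
u^{(l)}_{a,b}=\sum_t(Q^{t+1})_{|k|}^{1/2}\,q^{t|m|}\,\pi(Q^t)\,E_t .
\]
By Peter-Weyl orthogonality, the polynomials $\pi$ are orthogonal for the weight $w(t)=(AQ)^t(BQ)_t/(Q)_t$. So $\pi$ is a multiple of the little $q$-Jacobi polynomial
\[
\pi_n(x)={}_2\phi_1(Q^{-n},ABQ^{n+1};AQ;Q,Qx).
\]
By \cite[(14.12.2)]{KLS10} its squared norm is
\[
h_n=\sum_tw(t)\pi_n(Q^t)^2=\frac{(AQ)^n\,(ABQ^{n+1})_\infty\,(Q)_n\,(BQ)_n}{(1-ABQ^{2n+1})\,(AQ)_\infty\,(AQ)_n}.
\]
Put
\[
\psi(t,n)=\mathrm{sgn}(q)^{(t-n)m}\,w(t)^{1/2}h_n^{-1/2}\,\pi_n(Q^t).
\]
This is an orthogonal matrix, since polynomials are dense in $L_2$ of a compactly supported measure. With $\theta=\frac2p-1\in(-1,1)$, the element $u^{(l)}_{a,b}D^{1/p}$ is a non-zero multiple of
\begin{equation}\label{Eqn=V}
V(E_n):=\sum_t|q|^{\theta(t-n)}\psi(t,n)\,E_t .
\end{equation}

\begin{lem}\label{Lem=Coefficients}
For $r\in\Z$ put $c_r(i,j,m)=\psi(n+r,n)$ if $n+r\ge0$, and $c_r(i,j,m)=0$ otherwise. The multiplier $M_r:e_{i,j}\ot z^m\mapsto c_r(i,j,m)\,e_{i,j}\ot z^m$ has completely bounded norm at most $C|q|^{|r|}$ on $L_p(\T;S_p)$.
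\end{lem}

\begin{proof}
Let $t=n+r\ge0$. Heine's transformation \cite[(III.1)]{GR04} can be written as
\[
{}_2\phi_1(x_1,x_2;x_3;Q,y)=\frac{(x_2)_\infty}{(x_3)_\infty(y)_\infty}\sum_{s\ge0}\frac{(x_3/x_2)_s\,(y)_s\,(x_1yQ^s)_\infty}{(Q)_s}\,x_2^s .
\]
By continuity this form holds for all $x_1$, provided that $|x_2|,|y|<1$. In our case $x_3/x_2=Q^{-n'}$ and $x_1y=Q^{r+1}$. Moreover,
\[
(Q^{-n'})_s\,x_2^s=(-1)^sQ^{s(s-1)/2}(AQ)^s(Q^{n'-s+1})_s ,
\]
and $(Q^{r+1+s})_\infty=0$ for $s<-r$. Inserting the formulas for $w(t)$ and $h_n$, we obtain
\begin{multline*}
c_r=F(AQ^{n+n'},AQ^{n'},AQ^n)\\
\times\sum_{s\ge\max(0,-r)}(-1)^sQ^{s(s-1)/2}\,|q|^{2s+r}\,q^{(2s+r)|m|}\,f_{r,s}(n)\,g_{r,s}(n'),
\end{multline*}
where
\begin{gather*}
F(x,y,z)=\Big(\frac{(1-Qx)(Qy)_\infty}{(Qz)_\infty}\Big)^{1/2},\qquad
g_{r,s}(n')=(Q^{n'-s+1})_s\Big(\frac{(Q)_{n'+r}}{(Q)_{n'}}\Big)^{1/2},\\
f_{r,s}(n)=\frac{(Q^{r+1+s})_\infty\,(Q^{n+r+1})_s}{(Q)_s\,(Q)_\infty}\Big(\frac{(Q)_{n+r}}{(Q)_n}\Big)^{1/2}.
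\end{gather*}
We set $f_{r,s}$ and $g_{r,s}$ equal to zero at arguments smaller than $-r$. The factor $(Q^{n'-s+1})_s$ vanishes for $s>n'$ and lies in $[0,1]$ otherwise. So $f_{r,s}$ and $g_{r,s}$ are bounded by a constant depending only on $q$.

The triangular projections onto $i\ge j$ and onto $i<j$ are completely bounded on $L_p(\T;S_p)$; see \cite{PX03}. On each triangle, a bounded function of $n$ or of $n'$ acts as left or right multiplication by a diagonal matrix. For $N\ge1$ the symbol $q^{N|m|}$ acts as convolution with a Poisson kernel, which is a complete contraction. Finally, $F$ is holomorphic on the polydisc of radius $1/Q>1$, so its Taylor coefficients are absolutely summable. The factor involving $F$ is therefore completely bounded on each triangle.

Since $2s+r\ge|r|$ in the sum above, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Basis}]
Let $\sigma_r$ be the complete contraction that sends $e_{i,j}\ot z^m$ to $e_{i+r,j+r}\ot z^m$, or to $0$ if an index becomes negative. By Lemma \ref{Lem=Coefficients} and since $|\theta|<1$, the series
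\[
V=\sum_{r\in\Z}|q|^{\theta r}\sigma_rM_r,\qquad V'=\sum_{r\in\Z}|q|^{-\theta r}M_r\sigma_{-r}
\]
converge absolutely in the completely bounded norm. The first one satisfies \eqref{Eqn=V}. The second satisfies $V'(E_t)=\sum_n|q|^{\theta(n-t)}\psi(t,n)E_n$. Since $\psi$ is orthogonal, $VV'$ and $V'V$ fix every $e_{i,j}\ot z^m$. These elements span a dense subspace, so $V'=V^{-1}$.
\end{proof}

\subsection{Consequences for multipliers}

\begin{cor}\label{Cor=Mikhlin}
\begin{enumerate}[(i)]
\item Let $M$ be a completely bounded Fourier multiplier symbol on $L_p(\T^3)$ and let $c(l,a,b)=M(2l,2a,2b)$. Then $T_c$ is completely bounded on $L_p(SU_q(2))$. This applies whenever $M\in C^3(\R^3\setminus\{0\})$ satisfies $|\partial^\beta M(\xi)|\le C|\xi|^{-|\beta|}$ for $|\beta|\le3$.
\item A central symbol $c(l,a,b)=\phi(2l)$ is completely bounded on $L_p(SU_q(2))$ if and only if $m\mapsto\phi(|m|)$ is a completely bounded multiplier on $L_p(\T)$.
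\end{enumerate}
\end{cor}

\begin{proof}
(i) The Riesz projections onto $m\ge0$ and onto $m<0$ are completely bounded on $L_p(\T;S_p)$, because $S_p$ is a UMD space \cite{PX03}. On each of the two ranges, $2l$, $2a$ and $2b$ are integral linear functions of $(i,j,m)$. So
\[
e_{i,j}\ot z^m\mapsto z_1^{2l}z_2^{2a}z_3^{2b}\,e_{i,j}\ot z^m
\]
is the orbit map of a trace preserving action of $\T^3$. It is thus a complete isometry into $L_p(\T^3;L_p(\T;S_p))$. It intertwines the multiplier of Theorem \ref{Thm=SU2} with the Fourier multiplier $M$, which proves the first assertion. The second is the Mikhlin theorem for UMD spaces \cite{Zim89}.

(ii) One direction is (i) with $M(\xi)=\phi(|\xi_1|)$. For the other, restrict the multiplier of Theorem \ref{Thm=SU2} to $i=j=0$.
\end{proof}

\end{document}
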